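# Quasi-isometric classification and rigidity of abelian-by-cyclic groups of finite torsion-free rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farb and Mosher classified the finitely presented, nonpolycyclic abelian-by-cyclic groups up to quasi-isometry. We classify all finitely generated abelian-by-cyclic groups that do not contain $\mathbb Z\wr\mathbb Z$, with no hypothesis on presentations, torsion or eigenvalues. For those of exponential growth we also prove a rigidity theorem. The main step shows that quasi-isometries preserve height in unimodular groups with both real and totally disconnected directions.

## 1. Results

Let $\Gamma=A\rtimes\langle t\rangle$ be finitely generated, with $A$ abelian and $\langle t\rangle\cong\mathbb Z$. Then $A$ is a finitely generated $\mathbb Z[t^{\pm1}]$-module. Call $n=\dim A\otimes\mathbb Q$ the *rank* of $\Gamma$. It is finite exactly when $A$ is a torsion module, that is, when $\Gamma$ does not contain $\mathbb Z\wr\mathbb Z$. **We assume throughout that the rank is finite.**

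Let $J$ be the *absolute Jordan form* of $t$ on $A\otimes\mathbb Q$: its complex Jordan form with each eigenvalue replaced by its modulus. Real powers $J^r$ are then defined. Choose a finitely generated subgroup $A_0$ that generates the module $A$, and put
$$A_+=\sum_{i\ge0}t^iA_0,\quad A_-=\sum_{i\le 0}t^iA_0,\qquad p=[A_+:tA_+],\quad q=[A_-:t^{-1}A_-].$$
These indices are finite because a nonzero polynomial annihilates $A$. They do not depend on $A_0$, since different choices give commensurable $A_\pm$. We call $(J,p,q)$ the *data* of $\Gamma$. Replacing $t$ by $t^{-1}$ changes the data to $(J^{-1},q,p)$.

If $A=\mathbb Z[t^{\pm1}]/(c_0+\dots+c_dt^d)$ with $c_0c_d\neq0$, then $p=|c_0|$ and $q=|c_d|$. In general, $\Gamma$ is polycyclic if and only if $p=q=1$. By [BS], it is finitely presented if and only if $\min(p,q)=1$.

**Theorem A (classification).** *Groups with data $(J,p,q)$ and $(J',p',q')$ are quasi-isometric if and only if, possibly after replacing $(J',p',q')$ by $(J'^{-1},q',p')$, there is $r>0$ such that*
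$$J'\text{ is conjugate to }J^r,\qquad p'=p^r,\qquad q'=q^r,$$
*and $r$ is rational unless $p=q=1$.*

**Theorem B (rigidity).** *Suppose $\Gamma$ has exponential growth, and let $\Lambda$ be any finitely generated group quasi-isometric to $\Gamma$. Then a finite-index subgroup $\Lambda_1\le\Lambda$ has a locally finite normal subgroup $W$ with $\Lambda_1/W\cong A_1\rtimes\mathbb Z$, where $A_1$ is torsion-free abelian of rank $n$.*

*If $\gcd(p,q)=1$, then $W$ is finite. In that case Theorem A determines the possible groups $\Lambda_1/W$.*

### Previous results and what is new

* Farb and Mosher [FM2] proved both theorems for finitely presented nonpolycyclic groups, the case $q=1<p$.
* Bridson and Gersten [BG] obtained the nilpotent case of the classification from Pansu's theorem.
* Eskin, Fisher and Whyte [EFW] treated Sol and the lamplighter groups, which have $n=0$.
* Peng [Pe] treated the polycyclic case without eigenvalues of modulus one. See [Dy, DFX] for the associated rigidity theorems.
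* A 2026 preprint of OpenAI [O] proves that virtual polycyclicity is a quasi-isometry invariant. It does so through a height theorem for self-quasi-isometries of connected unimodular real-triangulable Lie groups.
* The rigidity theorem for horospherical products in [Fe] concerns the non-unimodular case. Those spaces are not quasi-isometric to finitely generated groups [DN].

The main new case is $n\ge1$ and $p,q>1$, which comprises **all infinitely presented groups of finite positive rank**. None of the results above covers it. Theorem A also proves the classification of polycyclic abelian-by-cyclic groups conjectured in [FM3, §5], with arbitrary eigenvalues, although that case is close to [O].

**Examples.**

1. Let $a>b\ge1$ be coprime. The group $\mathbb Z[1/ab]\rtimes_{a/b}\mathbb Z$ has data $(a/b,a,b)$. By Theorems A and B, every finitely generated group quasi-isometric to it is commensurable with it up to finite kernels. The case $b=1$ is due to Farb and Mosher. The first new case is $\mathbb Z[1/6]\rtimes_{3/2}\mathbb Z$.

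2. The groups $\mathbb Z[1/m]^2\rtimes_{\mathrm{diag}(m,1/m)}\mathbb Z$ for $m=2,3$ are not quasi-isometric. This is so although the matrices have determinant one and are real powers of each other.

3. For $A=\mathbb Z[t^{\pm1}]/(60t^2-t+60)$, the torsion-free group $\Gamma$ has data $(I_2,60,60)$. So does $\mathbb Z^2\times(\mathbb Z/60\wr\mathbb Z)$. By Dyubina's observation [Du], $\Gamma$ is therefore quasi-isometric to $\mathbb Z^2\times(\mathrm{Alt}_5\wr\mathbb Z)$. Thus the coprimality hypothesis in Theorem B cannot be dropped, even for torsion-free $\Gamma$.

**Sources of ideas.** Extracting an average slope from an invariant measure goes back to Shalom [Sh]. Lemma 3.2 is a concrete form of the cohomology vanishing in [Sh, CT]. Comparing height range with volume to exclude folding, and then passing to boundary maps, is also the scheme of [O] for Lie groups, with antecedents in [EFW]. Section 6 follows [FM2]. The proof of the height theorem below does not use results from these papers.

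## 2. Models

A *model* is a group $G=U\rtimes\langle t\rangle$ with $tut^{-1}=\alpha(u)$. Here $U=V\times H^+\times H^-$ is locally compact abelian, $\alpha$ preserves the three factors, and the following hold.

* $V$ is a finite-dimensional real vector space on which $\alpha$ has positive eigenvalues.
* $H^\pm$ has a compact open subgroup $O^\pm$, with $\alpha O^+\supset O^+$ and $\alpha O^-\subset O^-$. The subgroups $\alpha^kO^\pm$, $k\in\mathbb Z$, have union $H^\pm$ and trivial intersection.
* $\alpha$ preserves Haar measure on $U$. Hence Haar measure $|\cdot|$ on $G$ is bi-invariant.

The data of $G$ are $(\alpha|_V,\,[O^-:\alpha O^-],\,[\alpha O^+:O^+])$. We often use the identity
$$(ut^k)^{-1}(u't^{k'})=\alpha^{-k}(u'-u)\,t^{k'-k}.\tag{2.1}$$

**Lemma 2.1.** *$\Gamma$ is quasi-isometric to a model with the same data. Models with the same data, up to conjugacy of the matrix, are quasi-isometric.*

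*Proof.* Choose $A_0$ spanning $A\otimes\mathbb Q$. We first show that $A_+\cap A_-$ is a finitely generated group. Present the module $A$ on generators of $A_0$, with finitely many relators $R_i$ whose $t$-degrees lie in $[0,d]$. An element of $A_+\cap A_-$ has representatives $P_+$ and $P_-$ with degrees $\ge0$ and $\le0$ respectively. Write $P_+-P_-=\sum c_{ij}t^jR_i$ with $c_{ij}\in\mathbb Z$. Then
$$P_+-\sum_{j\ge0}c_{ij}t^jR_i=P_-+\sum_{j<0}c_{ij}t^jR_i$$
is a representative with degrees in $[0,d]$. This proves the claim.

Put $V=A\otimes\mathbb R$, $H^-=\varprojlim A/t^iA_+$ and $H^+=\varprojlim A/t^{-i}A_-$. Let $O^\mp$ be the closure of the image of $A_\pm$. Since $A=A_++A_-$, the group $A$ maps onto $U/(V\times O^+\times O^-)$. The kernel $A_+\cap A_-$ maps with finite kernel onto a lattice in $V$. So $A$ maps with finite kernel onto an $\alpha$-invariant cocompact lattice in $U$. Hence $\alpha$ preserves Haar measure, and $\Gamma$ is quasi-isometric to $U\rtimes\mathbb Z$.

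By the real Jordan decomposition, $\alpha|_V$ is the commuting product of a conjugate of $J$ and a matrix whose integer powers are bounded. By (2.1), deleting the second factor does not change the quasi-isometry type.

Finally, each element of $H^-$ has a unique expansion $\sum_{i\gg-\infty}\alpha^id_i$, with digits in a transversal of $O^-/\alpha O^-$ containing $0$. So two such groups with equal index admit a bijection that matches the cosets of $\alpha^kO^-$ for every $k$. The same holds for $H^+$. By (2.1), these bijections and a linear conjugacy give a quasi-isometry. ∎

**Sufficiency in Theorem A.** The finite-index subgroup $U\rtimes\langle t^a\rangle$ has data $(J^a,p^a,q^a)$. With Lemma 2.1, this settles rational $r$. If $p=q=1$, both models are cocompact in $V\rtimes_J\mathbb R$. ∎

### Geometry of a model

Split $V=V^+\oplus V^0\oplus V^-$ according to whether the eigenvalues are $>1$, $=1$ or $<1$. Put $U^\pm=V^\pm\times H^\pm$. Choose norms such that $\alpha^{\mp1}$ strictly contracts $V^\pm$. Let $B^0$ be the unit ball of $V^0$, and let $B^\pm$ be the product of the unit ball of $V^\pm$ with $O^\pm$. Give $G$ the word metric for $\{t^{\pm1}\}\cup B$, where $B=B^++B^0+B^-$.

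Define $\delta\ge0$ by $|\alpha B^\pm|=e^{\pm\delta}|B^\pm|$. If $\delta=0$, then $U^\pm=0$ and $G$ is nilpotent, of polynomial growth. Otherwise $G$ has exponential growth. We assume $\delta>0$ until §6.

The letter $C$ denotes varying constants that depend only on the groups and the quasi-isometry constants.

For $x=ut^k$, write $u=x^++x^0+x^-$ and define the *height* $h(x)=\delta k$. Put
$$\operatorname{top}(x,y)=\inf\{\delta k:x^+-y^+\in\alpha^kB^+\},\qquad \operatorname{bot}(x,y)=\sup\{\delta k:x^--y^-\in\alpha^kB^-\},$$
$$I(x,y)=\big[\min(h(x),h(y),\operatorname{bot}(x,y)),\ \max(h(x),h(y),\operatorname{top}(x,y))\big].$$
*Flipping* $G$ means replacing $t$ by $t^{-1}$. It exchanges $U^+$ with $U^-$ and turns $h,\operatorname{top},\operatorname{bot}$ into $-h,-\operatorname{bot},-\operatorname{top}$. So every statement below has a mirror image.

Since $O^+$ is a subgroup and $\alpha^{-1}$ strictly contracts $V^+$, we have:

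**(G1)** $\operatorname{top}(x_0,x_m)\le\max_i\operatorname{top}(x_i,x_{i+1})+C\log(m+1)$. Moreover, if $\epsilon>0$ and $\operatorname{top}(x_i,x_{i+1})\le a-\epsilon i$ for all $i\ge0$, then $x_i^+$ converges to some $\xi$ with $\operatorname{top}(x_0,\xi)\le a+C_\epsilon$.

Adjacent points satisfy $\operatorname{top}(x,y)\le h(x)$. Therefore:

**(G2)** $\operatorname{top}(x,y)\le h(x)+C\,d(x,y)$.

**(G3)** If $x,y$ are joined by $m$ bounded steps at heights in $[a,b]$, then $I(x,y)$ lies in the $O(\log(m+2))$-neighbourhood of $[a,b]$.

To handle $V^0$, let $\nu=\log(\alpha|_{V^0})$, which is nilpotent. For integers $L\ge1$ put $Z_L=\sum_{j\ge0}(L\nu)^jB^0$. This is a symmetric convex body with $L\nu Z_L\subset Z_L$. Hence:

**(Z1)** $\alpha^iZ_L\subset CZ_L$ for $|i|\le3L$, and $(\alpha-1)Z_L\subset CL^{-1}Z_L$.

We also have:

**(Z2)** Elements of $LZ_L$ have word length $O(L)$. Elements of $C\sqrt L\,Z_L$ have word length $o(L)$.

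Indeed, let $d=\dim V^0\geq 1$. Inverting a Vandermonde matrix gives $(L\nu)^j=\sum_{0\le i<d}c_{ji}\alpha^{iL}$, with coefficients independent of $L$. This proves the first assertion. The second follows because $\sqrt L Z_L\subset\ell Z_\ell$ for $\ell=\lceil L^{1-1/(2d)}\rceil$.

**Theorem C (height rigidity).** *Let $F:G\to G'$ be a quasi-isometry between models with $\delta,\delta'>0$. After flipping $G'$ if necessary, there are $c\in\mathbb R$ and bijections $\varphi^\pm:U^\pm\to U'^\pm$ such that:*

1. *$h'(F(x))=h(x)+c+O(1)$;*
2. *after a bounded perturbation of $F$, we have $F(x)^\pm=\varphi^\pm(x^\pm)$;*
3. *$\varphi^+$ changes $\operatorname{top}$, and $\varphi^-$ changes $\operatorname{bot}$, by $c+O(1)$.*

*All bounds depend only on $G$, $G'$ and the quasi-isometry constants.*

We prove this in §§3–5. After a bounded perturbation, $F$ and a coarse inverse $\bar F$ are Borel and $\kappa$-Lipschitz, and both composites are within $\kappa$ of the identity. (Word metrics are integer-valued, so no additive constant is needed.) Fix $\kappa$. All estimates will be uniform over such pairs. Write $f=h'\circ F$, $\operatorname{osc}=\max-\min$, and $\Delta_sg(x)=g(xs)-g(x)$.

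## 3. Counting and smoothing

**Lemma 3.1.** *Let $x,g\in G$, $y\in G'$, $L\ge2$ and $R\ge0$. If $u$ is uniformly distributed in $B^+$, then*
$$\mathbb P\big(d(y,F(xug))\le L\ \text{ and }\ |I(y,F(xug))|\le R\big)\le CL^Ce^{R+h(g)}.$$

*Proof.* Translate so that $y=e$. Let $E(L,R)=\{y':d(e,y')\le L,\ |I(e,y')|\le R\}$. For $y'$ in this set, there are $O(L^3)$ possibilities for $h'(y')$ and $I(e,y')=[a,b]$. Given these, $y'^+$ and $y'^-$ lie in sets of measure $Ce^b$ and $Ce^{-a}$, and $\|y'^0\|\le CL^C$. So $|E(L,R)|\le CL^Ce^R$.

The $1$-neighbourhood of $E(L,R)$ lies in $E(L+1,R+C)$. Hence $E(L,R)$ is covered by $CL^Ce^R$ balls of radius $2$. If $F(xug)$ and $F(xu'g)$ lie in one such ball, then $d(ug,u'g)\le C$. By (G2), $\operatorname{top}(u,u')\le h(g)+C$. So each ball has probability at most $Ce^{h(g)}$. ∎

Take $y=F(x)$ and $g=s^L$, and use (G3). For fixed $s\in G$ with $h(s)<0$ and fixed $\epsilon>0$, we obtain
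$$\mathbb P\Big(\operatorname*{osc}_{0\le i\le L}f(xus^i)\le(|h(s)|-\epsilon)L\Big)\to0\qquad(L\to\infty),\tag{3.1}$$
uniformly in $x$ and $F$.

Let $\operatorname{Hom}(G,\mathbb R)$ be the space of continuous homomorphisms. They vanish on $U^\pm$, so this space is finite-dimensional.

**Lemma 3.2.** *Let $g:G\to\mathbb R$ range over Borel functions with a fixed Lipschitz constant. There are Borel maps $g_\ell:G\to\mathbb R$ and $b_\ell:G\to\operatorname{Hom}(G,\mathbb R)$, for integers $\ell\geq1$, such that:*

* *$|g_\ell-g|\le C\ell$ and $\|b_\ell\|\le C$;*
* *$b_\ell$ is $C/\ell$-Lipschitz;*
* *$\Delta_sg_\ell(x)-b_\ell(x)(s)\to0$ as $\ell\to\infty$, uniformly in $g$, in $x$, and in $s$ in bounded sets.*

*Proof.* Let $a$ be the convolution square of the uniform distribution on $\{0,\dots,\ell-1\}$. Let $\rho=\rho_0*\rho_0$, where $\rho_0$ is the uniform density on
$$\alpha^{3\ell}B^++\ell Z_\ell+\alpha^{-3\ell}B^-.$$
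Define a probability density on $G$ by $\mu(t^kw)=a(k)\rho(w)$. By (Z2) it is supported in a ball of radius $C\ell$. Put $g_\ell(x)=\int g(xy)\,d\mu(y)$.

Left translation of $\mu$ by $t$ shifts $a$. Left translation by $u\in B$ shifts $\rho$ by $\alpha^{-k}u$ on the $k$-th fibre. The first and second differences of $a$ have $\ell^1$-norms $O(\ell^{-1})$ and $O(\ell^{-2})$. For $|k|\le2\ell$, contraction and (Z1) give two estimates:

* shifting $\rho_0$ by $\alpha^{-k}u$ changes it in $L^1$ by at most $C\|u_V\|/\ell$, where $u_V$ is the $V$-component of $u$;
* shifting $\rho_0$ by $\alpha^{-k}(\alpha-1)u$ changes it by at most $C/\ell^2$.

Consequently, for generators $s,s'$,
$$\|(s-1)\mu\|_1\le C/\ell,\qquad\|(s-1)(s'-1)\mu\|_1\le C/\ell^2.$$
For two elements of $B$, one puts one difference on each factor $\rho_0$. For $(t^{\pm1}-1)(u-1)\mu$, the second estimate controls the dependence of the shift on $k$.

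These signed measures have total mass zero and support of diameter $O(\ell)$. So $g_\ell$ is $C$-Lipschitz, and $|\Delta_ug_\ell|\le C\|u_V\|$ for $u\in B$. Also $\Delta_sg_\ell$ is $C_s/\ell$-Lipschitz, first for generators and then for every $s$.

The functions $s\mapsto\Delta_sg_\ell(x)$ are thus locally bounded and equicontinuous. Their additivity defect is $\Delta_{s'}g_\ell(xs)-\Delta_{s'}g_\ell(x)$, which tends to zero. By Arzelà–Ascoli, any sequence of them with $\ell\to\infty$ has a subsequence converging locally uniformly to an element of $\operatorname{Hom}(G,\mathbb R)$.

Fix $s_1,\dots,s_d$ such that $b\mapsto(b(s_i))_i$ is an isomorphism $\operatorname{Hom}(G,\mathbb R)\to\mathbb R^d$. Define $b_\ell$ by $b_\ell(x)(s_i)=\Delta_{s_i}g_\ell(x)$. It has the required properties. ∎

## 4. The average vertical speed

Let $N_R$ denote the $R$-neighbourhood, and put $\partial_R\Omega=N_R(\Omega)\cap N_R(G\setminus\Omega)$. Bounded Borel sets $\Omega_j$ form a *Følner sequence* if $|\partial_R\Omega_j|/|\Omega_j|\to0$ for every $R$. Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$.

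**Proposition 4.1.** *For any sequence of pairs $(F_j,\bar F_j)$ and any Følner sequence $\Omega_j$ in $G$,*
$$\limsup_{m\to\infty}\ \lim_{j\to\omega}\frac1{|\Omega_j|}\int_{\Omega_j}\frac{|\Delta_{t^{-m}}f_j|}{m}\le\delta .$$

*Proof.* **Two invariant means.** Put $\Omega'_j=\bar F_j^{-1}(\Omega_j)$. Covering by balls shows that $|F_j^{-1}(E)|\le C|N_1(E)|$, and likewise for $\bar F_j$. We also have
$$\partial_R\Omega_j'\subset\bar F_j^{-1}(\partial_{\kappa R}\Omega_j),\qquad \Omega_j\setminus\partial_\kappa\Omega_j\subset F_j^{-1}(\Omega_j').$$
It follows that $|\Omega'_j|\asymp|\Omega_j|$ for large $j$, and that $\Omega'_j$ is a Følner sequence.

For a uniformly bounded sequence $\psi=(\psi_j)$ of Borel functions on $G$, let $\mathbf m(\psi)$ be the $\omega$-limit of the averages of $\psi_j$ over $\Omega_j$. Define $\mathbf m'$ similarly on $G'$. Both means are invariant under right translations.

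Such sequences form a commutative $C^*$-algebra. Passing to its spectrum, we regard them as random variables on a probability space, on which each group element acts by a measure-preserving transformation. We now suppress $j$.

If $\psi\ge0$ on $G'$ is bounded and $\epsilon$-Lipschitz, then
$$\mathbf m(\psi\circ F)\le C(\mathbf m'(\psi)+\epsilon).\tag{4.1}$$
To see this, integrate $\psi(Fx)\le\epsilon+C\int_{N_1(Fx)}\psi$ over $\Omega\setminus\partial_\kappa\Omega$. Only points of $N_1(\Omega')$ occur on the right, and each occurs for a set of $x$ of bounded measure.

**The slope of the inverse map.** Apply Lemma 3.2 on $G'$ to $g=h\circ\bar F$. The $b_\ell$ are bounded in $L^2(\mathbf m')$. By Mazur's lemma, suitable convex combinations of tails of this sequence converge in norm. Take the same combinations of the $g_\ell$. We may thus assume that $b_\ell\to\beta$ in $L^2$, that each $g_\ell-g$ is bounded, and that the other conclusions of Lemma 3.2 still hold. The limit $\beta$ is $G'$-invariant, because $b_\ell$ is $C/\ell$-Lipschitz.

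For a group element $s$, let $E_s$ be conditional expectation onto the $s$-invariant functions. It annihilates $\Delta_s(g_\ell-g)$, so $E_s\Delta_sg=\beta(s)$. Birkhoff's theorem now gives
$$\frac1L\operatorname*{osc}_{0\le i\le L}\Delta_{s^i}g\to|\beta(s)|\quad\text{almost everywhere.}$$
Suppose $h'(s)<0$. By the Følner property, averaging a function over right translates by $B'^+$ does not change its mean. So (3.1), applied to $\bar F$, shows that $|\beta(s)|\ge|h'(s)|$ almost everywhere.

Take $s=zt^{-1}$, with $z$ in a countable dense subset of $V'^0$. Almost everywhere, $|\beta(z)-\beta(t)|\ge\delta'$ for all these $z$. This forces $\beta$ to vanish on $V'^0$. So $\beta$ takes values in the closed set
$$\Sigma=\{\lambda h':|\lambda|\ge1\}.$$

**The chain rule.** Apply (4.1) to $\|b_\ell-b_k\|$ and to $\operatorname{dist}(b_\ell,\Sigma)$. It shows that $b_\ell\circ F$ converges in $L^1(\mathbf m)$ to $\lambda h'$, where $\lambda$ is a bounded random variable with $|\lambda|\ge1$. This $\lambda$ is $G$-invariant, since $b_\ell\circ F$ is $C/\ell$-Lipschitz.

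The elements $s(x)=F(x)^{-1}F(xt^{-1})$ are bounded. Therefore
$$\Delta_{t^{-1}}(g_\ell\circ F)(x)=b_\ell(Fx)(s(x))+o(1),$$
and this converges in $L^1(\mathbf m)$ to $\lambda\,\Delta_{t^{-1}}f$. For each $\ell$, the function $g_\ell\circ F-h$ is bounded. Applying $E_t$ therefore gives
$$-\delta=\lambda\,E_t\Delta_{t^{-1}}f.$$
So $|E_t\Delta_{t^{-1}}f|\le\delta$, and the mean ergodic theorem completes the proof. ∎

## 5. Proof of Theorem C

We treat typical vertical segments first, then typical rays from an arbitrary point, and then every vertical line. Convergence in probability is as $L\to\infty$, uniformly in $x$ and $F$.

**Proposition 5.1.** *Let $u\in B^+$ and $v\in\alpha^{-L}B^-$ be independent and uniform. Put $\gamma(i)=xuvt^{-i}$ and*
$$X=\frac1{\delta L}\operatorname*{osc}_{0\le i\le L}f(\gamma(i)),\qquad Y=\frac{|f(\gamma(L))-f(\gamma(0))|}{\delta L}.$$
*Then $X\to1$ and $Y\to1$ in probability.*

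Note that $\gamma(0)$ is within distance $1$ of $xv$, and $\gamma(L)$ is within distance $1$ of $xut^{-L}$.

*Proof.* Translating, assume $x=e$. It suffices to prove convergence along $\omega$ for arbitrary sequences $F_j$ and $L=L_j\to\infty$. Put
$$P_L=B^++\sqrt L\,Z_L+\alpha^{-L}B^-,\qquad\Omega_L=\{wt^{-i}:w\in P_L,\ 0\le i<L\}.$$
This is a Følner sequence. Indeed, for $\sqrt L\le i\le L-\sqrt L$, a bounded move from $wt^{-i}$ changes $w$ by an element of $o(1)P_L$, where only the real coordinates are scaled. Each of the other $O(\sqrt L)$ relevant levels contributes $O(|P_L|)$ to $N_R(\Omega_L)$.

Let $z$ be independent and uniform in $\sqrt LZ_L$, and put $\gamma_z(i)=uvzt^{-i}$. By (Z1) and (Z2), $d(\gamma_z(i),\gamma(i))=o(L)$ for $0\le i\le L$.

The total variation of a finite real sequence is at least twice its oscillation minus the distance between its endpoints. Apply this to $f\circ\gamma_z$ along each residue class modulo $m$, and average over the classes. We get
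$$\frac1m\sum_{0\le i<L}|\Delta_{t^{-m}}f(\gamma_z(i))|\ge\delta L(2X-Y)-Cm-o(L).$$
Proposition 4.1 gives $\lim_\omega\mathbb E(2X-Y)\le1$. On the other hand $Y\le X$, and (3.1), conditioned on $v$, gives $\mathbb E(1-X)_+\to0$. Hence
$$\mathbb E|X-1|+\mathbb E|X-Y|=\mathbb E(2X-Y-1)+2\,\mathbb E(1-X)_+$$
tends to $0$ along $\omega$. ∎

**Proposition 5.2.** *For $u$ uniform in $B^+$, we have $|f(xut^{-L})-f(x)|/(\delta L)\to1$ in probability.*

*Proof.* Fix a large integer $k$. Put $\ell=L/k$ and $L_i=\lfloor i\ell\rfloor$. The constants $C$ below do not depend on $k$, and $\approx$ means equality up to $o(L)$ for fixed $k$.

Take three independent copies $u_1,u_2,u_3$ of $u$, and put
$$y_a^i=F(xu_at^{-L_i}),\qquad\eta_a^i=h'(y_a^i).$$
We claim that, with probability tending to $1$, every pair $a\neq b$ has one of the following types at each time $1\le i\le k$:

* type $0$: $|\eta^i_a-\eta^i_b|\approx2\delta i\ell$;
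* type $+$: $\eta^i_a\approx\eta^i_b$ and $I(y^i_a,y^i_b)\approx[\eta^i_a,\ \eta^i_a+\delta i\ell]$;
* type $-$: $\eta^i_a\approx\eta^i_b$ and $I(y^i_a,y^i_b)\approx[\eta^i_a-\delta i\ell,\ \eta^i_a]$.

To see this, choose an independent uniform $v\in\alpha^{-L_i}B^-$. Up to bounded error, the path $F(xu_avt^{-j})$, $0\le j\le L_i$, runs from $F(xv)$ to $y_a^i$. By Proposition 5.1,
$$\eta_a^i\approx f(xv)\pm\delta i\ell,$$
and the heights along the path lie between those of its endpoints, up to $o(L)$.

If the signs for $a$ and $b$ differ, the pair has type $0$. If they agree, (G3) puts $I(y_a^i,y_b^i)$ in an $o(L)$-neighbourhood of one of the two stated intervals. Lemma 3.1, conditioned on $u_a$, shows that its length is at least $\delta i\ell-o(L)$. This proves the claim.

At time $k$, two of the three signs agree. Suppose this pair $a,b$ has type $+$; type $-$ is the mirror image. From time $i$ to time $i-1$, each point moves by at most $C\ell$. So if the pair has type $+$ at time $i$, then
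$$\operatorname{top}(y_a^i,y_b^i)\approx\eta_a^i+\delta i\ell,\qquad \operatorname{top}(y_c^i,y_c^{i-1})\le\eta_a^i+C\ell\quad(c=a,b),$$
where the inequality comes from (G2). Suppose $i$ exceeds a sufficiently large constant $i_0$, independent of $k$. Then (G1), used in both directions, gives
$$\operatorname{top}(y_a^{i-1},y_b^{i-1})=\operatorname{top}(y_a^i,y_b^i)+O(1).$$
Both heights at time $i-1$ are within $C\ell$ of $\eta_a^i$. This excludes types $0$ and $-$ at time $i-1$.

So type $+$ persists down to time $i_0$, and
$$\eta_a^k+\delta L\approx\eta_a^{i_0}+\delta i_0\ell=f(x)+O(L/k).$$
Thus, with probability tending to $1$, at least one of three independent samples satisfies
$$\big|\,|f(xut^{-L})-f(x)|-\delta L\,\big|\le CL/k.$$
The cube of the failure probability for one sample therefore tends to $0$. Since $k$ is arbitrary, the proposition follows. ∎

**Corollary 5.3.** *There are a uniform constant $L_0$ and a sign $\sigma=\sigma(F)$ such that $\sigma\cdot(f(xt^L)-f(x))\ge\delta L/2$ for all $x\in G$ and $L\ge L_0$.*

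*Proof.* With $u,v$ as in Proposition 5.1, consider the four points
$$x,\qquad xut^{-L},\qquad xv=(xt^{-L})\,\alpha^L(v)\,t^L,\qquad xt^{-L}.$$
With probability tending to $1$, each of the three successive differences of $f$ is $\pm\delta L+o(L)$. This follows from Proposition 5.2, Proposition 5.1 and the mirror image of Proposition 5.2, respectively. A sum of three signs is nonzero. So $|f(x)-f(xt^{-L})|\ge\delta L-o(L)$ for every $x$.

Replacing $L$ by $L+1$, or $x$ by $xt$, changes this difference by $O(1)$. So for large $L$ its sign depends only on the line $x\langle t\rangle$. By (Z1) and (Z2), for $u,w\in U$,
$$d(ut^i,uwt^i)=o(|i|)\quad\text{as }i\to\pm\infty,\text{ if }w\in U^\pm+V^0.\tag{5.1}$$
Hence all lines have the same sign. ∎

**Boundary maps.** Flip $G'$ so that $\sigma=+$. By Corollary 5.3, (G2) and (G1), $F(ut^i)^+$ converges as $i\to-\infty$. By (5.1) and (G2), the limit depends only on $u^+$. Call it $\varphi^+(u^+)$. The same estimates give
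$$\operatorname{top}(F(x),\varphi^+(x^+))\le f(x)+C.$$
Define $\varphi^-$ symmetrically. By (2.1), a bounded perturbation achieves $F(x)^\pm=\varphi^\pm(x^\pm)$ without changing $f$.

Do the same for $\bar F$. If its sign were negative, then $(\bar FF(x))^-$ would depend only on $x^+$. For $0\ne v\in U^-$, comparing $t^k$ with $vt^k$ would then give $\operatorname{bot}(0,v)\ge\delta k-C$ for all $k$, which is false. So $\bar F$ has positive sign. Both composites are at bounded distance from the identity at every height. Hence the boundary maps of $\bar F$ are inverse to $\varphi^\pm$.

**Bounded error.** Let $a\in U^+$. If $\operatorname{top}(x^+,a)\le h(x)$, then replacing $x^+$ by $a$ moves $x$ by at most $1$. So
$$\operatorname{top}(\varphi^+x^+,\varphi^+a)\le f(x)+C.\tag{5.2}$$
Now suppose that $\operatorname{top}(x^+,a)=h(x)$, and that the left side of (5.2) equals $f(x)-\delta'm$ with $m\ge0$. Apply (5.2) for $\bar F$ at the point $F(x)t^{-m}$, and then Corollary 5.3 for $\bar F$:
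$$h(x)\le h\big(\bar F(F(x)t^{-m})\big)+C\le h(x)-\delta'm/2+C.$$
So $m\le C$. We have proved
$$\operatorname{top}(x^+,a)=h(x)\ \Longrightarrow\ \operatorname{top}(\varphi^+x^+,\varphi^+a)=f(x)+O(1).\tag{5.3}$$
Thus $(x^+,h(x))$ determines $f(x)$ up to $O(1)$. By symmetry, so does $(x^-,h(x))$. Putting $\theta(k)=f(t^k)$, we obtain
$$f(ut^k)=f(u^+t^k)+O(1)=\theta(k)+O(1).$$

For $k\ge l$, the set $\alpha^kB^+$ contains at least $e^{\delta(k-l)}$ points with pairwise $\operatorname{top}$ greater than $\delta l$. By (5.3) and Corollary 5.3, their images have pairwise $\operatorname{top}$ in $[\theta(l)-C,\theta(k)+C]$. By volume, there are at most $Ce^{\theta(k)-\theta(l)}$ such images. Hence
$$\theta(k)-\theta(l)\ge\delta(k-l)-C.$$
The same inequality for $\bar F$ gives the reverse bound. This proves statement 1 of Theorem C. Statement 3 then follows from (5.3) and its mirror image. ∎

## 6. Necessity in Theorem A

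### The indices

We set this up in a form that also applies in §7. Let $K\rtimes\langle s\rangle$ be generated by $s$ and a set $S\subset K$. Let $\tau$ be a homomorphism to $\mathbb R$ with kernel $K$ and $\tau(s)>0$. Put
$$K_+=\langle s^iSs^{-i}:i\ge0\rangle,\qquad K_-=\langle s^iSs^{-i}:i\le0\rangle.$$
Join each coset $gK_+$ to $gs^{-1}K_+$ by an edge of length $\tau(s)$. This gives a tree in which each vertex has one neighbour below and $[K_+:sK_+s^{-1}]$ neighbours above. For a model, with $S=B$ and $\tau=h$, we have $K_+=V\times H^+\times O^-$, and the index is $p$.

The vertex $gK_+$ corresponds to the component of $g$ in the subgraph $\{\tau\ge\tau(g)\}$ of the Cayley graph. So the distance from $gK_+$ to $g'K_+$ is
$$\tau(g)+\tau(g')-2\operatorname{low}(g,g'),$$
where $\operatorname{low}(g,g')$ is the maximum, over edge paths from $g$ to $g'$, of the minimum height on the path.

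A quasi-isometry that preserves heights up to $O(1)$ preserves $\operatorname{low}$ up to $O(1)$. It therefore induces a coarsely surjective map of trees that preserves distances and heights up to $O(1)$. The mirror statements hold for $K_-$.

**Lemma 6.1.** *Suppose there is such a map between trees with upward valences $p<\infty$ and $p_1$, and edge lengths $\delta$ and $r\delta$. Then $p_1=p^r$. If $p>1$, then $r$ is rational.*

*Proof.* The map induces a bijection of upward ends. It preserves, up to $O(1)$, the height $a$ at which two ends separate. The largest number of ends that separate pairwise at heights in $[0,R]$ is comparable to $p^{R/\delta}$ in one tree, and to $p_1^{R/(r\delta)}$ in the other. So $p_1=p^r$.

With the metrics $p^{-a/\delta}$, the two spaces of ends are the $p$-adic and $p_1$-adic numbers with their standard metrics, and the bijection is bilipschitz. Cooper's theorem [FM1, appendix, Corollary 10.11] says that if $\mathbb Q_m$ and $\mathbb Q_{m'}$ are bilipschitz equivalent, for integers $m,m'\ge2$, then $m$ and $m'$ have a common positive integer power. So $r\in\mathbb Q$ if $p>1$. ∎

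Let $F:G\to G'$ be a quasi-isometry of models with $\delta,\delta'>0$, and put $r=\delta'/\delta$. Apply Theorem C, and translate in $G'$ so that $c=0$ and $\varphi^\pm(0)=0$. Lemma 6.1 and its mirror image give $p'=p^r$ and $q'=q^r$, with $r$ rational unless $p=q=1$.

### The Jordan form

By Theorem C, $\varphi^+$ is a homeomorphism. So it maps the identity component $V^+$ onto $V'^+$. Put $J_1=J'^{1/r}$.

Let $0\neq v\in V^+$ and $k\ge0$. Divide the segment $[0,v]$ into $\lceil\|J^kv\|\rceil$ equal pieces. Consecutive division points have $\operatorname{top}\le-\delta k$, so their images have $\operatorname{top}\le-\delta k+C$. Summing over the pieces gives
$$\|J_1^k\varphi^+(v)\|\le C(1+\|J^kv\|).$$
The inverse map gives the symmetric inequality. So for $\lambda>1$ and $j\ge-1$, the map $\varphi^+$ sends the subspace
$$V_{\lambda,j}=\{v\in V^+:\|J^kv\|=O(\lambda^kk^j)\text{ as }k\to\infty\}$$
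homeomorphically onto the corresponding subspace for $J_1$. Their dimensions agree. For $j\ge0$, the difference $\dim V_{\lambda,j}-\dim V_{\lambda,j-1}$ counts the $\lambda$-blocks of size greater than $j$. Hence $J$ and $J_1$ have the same expanding blocks. By symmetry they have the same contracting blocks.

Finally, $F$ and $\bar F$ restrict to coarsely inverse maps between the closed, compactly generated subgroups $V^0\rtimes\mathbb Z$ and $V'^0\rtimes\mathbb Z$. These subgroups are therefore quasi-isometric. They are cocompact in the Carnot groups $V^0\rtimes\mathbb R$ and $V'^0\rtimes\mathbb R$. By Pansu's theorem [Pa], quasi-isometric Carnot groups are isomorphic. The dimension and the lower central series determine the ranks of all powers of $\nu$. So the unipotent blocks agree as well.

If $\delta=0$, then $\delta'=0$ by growth, and Pansu's theorem alone gives the conclusion. This proves Theorem A. ∎

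## 7. Proof of Theorem B

Let $G$ be a model for $\Gamma$. Let $\Phi:\Lambda\to G$ be a quasi-isometry with $\Phi(e)=e$ and coarse inverse $\bar\Phi$. The group $\Lambda$ is amenable, being quasi-isometric to $\Gamma$. We freely replace it by finite-index subgroups.

### Step 1. A height homomorphism

The maps $x\mapsto\Phi(g\bar\Phi(x))$, for $g\in\Lambda$, are quasi-isometries of $G$ with uniform constants. By Theorem C, the function $\eta=h\circ\Phi$ satisfies
$$\eta(gx)=\eta(g)+\sigma(g)\eta(x)+O(1),\qquad\sigma(g)=\pm1.$$
Since $\eta$ is unbounded, $\sigma$ is a homomorphism. Pass to its kernel. Then $\eta$ is a quasimorphism on an amenable group, so it is at bounded distance from a nonzero homomorphism $\tau:\Lambda\to\mathbb R$.

### Step 2. The image of $\tau$ is cyclic

Suppose $p>1$; the case $q>1$ is symmetric. By §6, $\Lambda$ quasi-acts coboundedly on the $(p+1)$-regular tree of $G$, fixing its lower end. By [MSW, Theorem 1], a cobounded quasi-action on a bushy tree of bounded valence is quasi-conjugate to an isometric action on a tree of bounded valence.

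The fixed end gives a Busemann homomorphism $\Lambda\to\mathbb Z$. Each element of its kernel fixes a vertex. Such an element has bounded quasi-orbits in the original tree, so $\tau$ vanishes on it. Thus $\tau$ factors through $\mathbb Z$.

Now suppose $p=q=1$, so that $U=\mathbb R^n$. Applying $\Phi$ shows:

$(*)$ Paths of length $m$ from $e$, on which $|\tau|$ stays below a fixed bound, have $O(m^n)$ possible endpoints.

It follows as in [O] that $\Lambda$ is virtually polycyclic. We recall the deduction. By $(*)$ and Gromov's polynomial growth theorem, $\ker\tau$ is locally virtually nilpotent. So $\Lambda$ is elementary amenable. It has type $FP_\infty$, since this property is a quasi-isometry invariant [Al]. An elementary amenable group of type $FP_\infty$ has a solvable finite-index subgroup with a finite classifying space [KMN]. Poincaré duality is a quasi-isometry invariant among groups with finite classifying spaces [Ge], and solvable Poincaré duality groups are polycyclic [Bi].

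By Mal'cev's theorem, we may therefore assume that $\Lambda$ is polycyclic with nilpotent derived subgroup $N$. It acts on $N/[N,N]$ by commuting automorphisms. The eigenvalues are given by finitely many characters $\chi:\Lambda\to\mathbb C^*$. For each $\chi$ there is a nonzero homomorphism $\xi:N\to\mathbb C$ with $\xi(gyg^{-1})=\chi(g)\xi(y)$.

We claim that each $\log|\chi|$ is a multiple of $\tau$. Otherwise there are $a,b\in\Lambda$ with $\tau(a)>0>\tau(b)$ and $|\chi(a)|,|\chi(b)|\ge2$. Choose an infinite word in $a,b$ whose prefixes $g_j$ have bounded $\tau$. Choose $y\in N$ with $\xi(y)\ne0$. The $2^m$ products
$$\prod_{j=1}^mg_jy^{\epsilon_j}g_j^{-1},\qquad\epsilon_j\in\{0,1\},$$
have distinct $\xi$-values. They are reached by paths of length $O(m)$ on which $\tau$ is bounded. This contradicts $(*)$.

If every $\log|\chi|$ vanished, all eigenvalues would be roots of unity by Kronecker's theorem. Then $\Lambda$ would be virtually nilpotent, contrary to exponential growth. So some $\log|\chi|$ is a nonzero multiple of $\tau$. On $\{|\tau|\le1\}$ all eigenvalues are bounded, so only finitely many integer characteristic polynomials occur. Hence $\tau(\Lambda)\cap[-1,1]$ is finite, and $\tau(\Lambda)$ is cyclic.

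### Step 3. The kernel

Write $\Lambda=K\rtimes\langle s\rangle$, with $K=\ker\tau$ and $\tau(s)=r\delta>0$. After bounded perturbations, $\Phi(K)\subset U$ and $\bar\Phi(U)\subset K$.

Every compact subset of $H^+\times H^-$ lies in a compact subgroup. So $\Phi$ maps each finitely generated subgroup of $K$ into a bounded neighbourhood of $V$. Conversely, $\bar\Phi(V)$ is coarsely connected, so it lies in a finitely generated subgroup $K_0\le K$.

Thus every finitely generated subgroup of $K$ containing $K_0$ is quasi-isometric to $\mathbb R^n$ and contains $K_0$ with finite index. A group quasi-isometric to $\mathbb R^n$ is virtually $\mathbb Z^n$ (see [BG]).

Fix a finite-index subgroup $\mathbb Z^n\le K_0$. It is commensurated by $\Lambda$, so conjugation gives a homomorphism $\rho:\Lambda\to\mathrm{GL}_n(\mathbb Q)$. The group $\rho(K)$ is locally finite, hence finite by Minkowski's bound. Replace $K$ by $K\cap\ker\rho$, and $\Lambda$ by the finite-index subgroup $K\rtimes\langle s\rangle$.

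Now every finitely generated subgroup of $K$ has centre of finite index. By Schur's theorem its derived subgroup is finite. So the torsion elements of $K$ form a locally finite subgroup $W$, normal in $\Lambda$, and $K/W$ is torsion-free abelian of rank $n$. This proves the first assertion.

### Step 4. Finiteness of $W$ when $\gcd(p,q)=1$

Choose a finite set $S\subset K$ that contains a basis of $\mathbb Z^n$ and generates $\Lambda$ together with $s$. Define $K_\pm$ as in §6.

We may assume that $K=K_+K_-$. Indeed, given $g\in K$, choose $u\in U$ with zero $H^-$-coordinate and with the same $H^+$-coordinate as $\Phi(g)$. Put $g_1=\bar\Phi(u)$. Since $\operatorname{low}$ and its mirror image are preserved up to $O(1)$,
$$g_1\in s^{-c}K_+s^c,\qquad g_1^{-1}g\in s^cK_-s^{-c},$$
with $c$ independent of $g$. Now replace $S$ by $\bigcup_{|i|\le c}s^iSs^{-i}$.

Put $p_1=[K_+:sK_+s^{-1}]$ and $q_1=[sK_-s^{-1}:K_-]$. By Lemma 6.1, $p_1=p^r$ and $q_1=q^r$, with $r$ rational unless $p=q=1$. So $p_1$ and $q_1$ are coprime.

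For $m\ge0$ put $D_m=K_+\cap s^mK_-s^{-m}$. Again because $\operatorname{low}$ and its mirror image are preserved, the $H^\pm$-coordinates of $\Phi(D_0)$ are bounded. So $D_0$ contains $\mathbb Z^n$ with finite index.

The identity $K=K_+K_-$ and its conjugate by $s^m$ give
$$s^mK_-s^{-m}=D_mK_-,\qquad K_+=(s^mK_+s^{-m})D_m.$$
Therefore
$$[D_m:D_0]=q_1^m,\qquad[D_m:s^mD_0s^{-m}]=p_1^m.$$
In particular, $W\cap D_m$ is finite. The groups $D_0$ and $s^mD_0s^{-m}$ meet $W$ in subgroups of the same order. So the integer $|W\cap D_m|/|W\cap D_0|$ divides both $q_1^m$ and $p_1^m$, and must equal $1$.

The groups
$$s^{-m}D_{2m}s^m=s^{-m}K_+s^m\cap s^mK_-s^{-m}$$
increase to $K$, and each meets $W$ in exactly $|W\cap D_0|$ elements. Hence $W$ is finite. ∎

## References

[Al] J. Alonso, *Finiteness conditions on groups and quasi-isometries*, J. Pure Appl. Algebra 95 (1994).

[BG] M. Bridson, S. Gersten, *The optimal isoperimetric inequality for torus bundles over the circle*, Quart. J. Math. 47 (1996).

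[Bi] R. Bieri, *Gruppen mit Poincaré-Dualität*, Comment. Math. Helv. 47 (1972).

[BS] R. Bieri, R. Strebel, *Almost finitely presented soluble groups*, Comment. Math. Helv. 53 (1978).

[CT] Y. Cornulier, R. Tessera, *On the vanishing of reduced 1-cohomology for Banach representations*, Ann. Inst. Fourier 70 (2020).

[DFX] T. Dymarz, D. Fisher, X. Xie, *A Tukia-type theorem for nilpotent Lie groups and quasi-isometric rigidity of solvable groups*, Adv. Math. (2025).

[DN] S. Deng, J. Ni, *The modular function of a group quasi-isometric to a horospherical product*, arXiv:2611.38766.

[Du] A. Dyubina, *Instability of the virtual solvability and the property of being virtually torsion-free for quasi-isometric groups*, Int. Math. Res. Not. (2000).

[Dy] T. Dymarz, *Large scale geometry of certain solvable groups*, Geom. Funct. Anal. 19 (2010).

[EFW] A. Eskin, D. Fisher, K. Whyte, *Coarse differentiation of quasi-isometries I, II*, Ann. of Math. 176 (2012), 177 (2013).

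[Fe] T. Ferragut, *Geometric rigidity of quasi-isometries in horospherical products*, Algebr. Geom. Topol. 26 (2026).

[FM1] B. Farb, L. Mosher, *A rigidity theorem for the solvable Baumslag–Solitar groups*, with an appendix by D. Cooper, Invent. Math. 131 (1998).

[FM2] B. Farb, L. Mosher, *On the asymptotic geometry of abelian-by-cyclic groups*, Acta Math. 184 (2000).

[FM3] B. Farb, L. Mosher, *Problems on the geometry of finitely generated solvable groups*, Contemp. Math. 262 (2000).

[Ge] S. Gersten, *Quasi-isometry invariance of cohomological dimension*, C. R. Acad. Sci. Paris 316 (1993).

[KMN] P. Kropholler, C. Martínez-Pérez, B. Nucinkis, *Cohomological finiteness conditions for elementary amenable groups*, J. Reine Angew. Math. 637 (2009).

[MSW] L. Mosher, M. Sageev, K. Whyte, *Quasi-actions on trees I. Bounded valence*, Ann. of Math. 158 (2003).

[O] OpenAI, *Quasi-isometric recognition of virtually polycyclic groups*, preprint, September 2026, github.com/openai/math.

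[Pa] P. Pansu, *Métriques de Carnot–Carathéodory et quasiisométries des espaces symétriques de rang un*, Ann. of Math. 129 (1989).

[Pe] I. Peng, *Coarse differentiation and quasi-isometries of a class of solvable Lie groups I, II*, Geom. Topol. 15 (2011).

[Sh] Y. Shalom, *Harmonic analysis, cohomology, and the large-scale geometry of amenable groups*, Acta Math. 192 (2004).
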